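\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Real}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\en}{\mathcal{E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dive}{\operatorname{div}}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newtheorem{Conjecture}{Conjecture}

\begin{document}

\title[Balls and shells maximise the first Robin eigenvalue]
{The maximisers of the first Robin eigenvalue with negative
boundary parameter in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in all sufficiently high dimensions and for every negative
boundary parameter, the first Robin eigenvalue attains its maximum among
bounded Lipschitz domains of given volume, and that every maximiser is a ball
or a spherical shell. This settles a conjecture of Freitas and
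Krej\v{c}i\v{r}\'{\i}k in these dimensions. The main tool is a Minkowski
inequality for non-convex sets with a remainder given by the isoperimetric
deficit.
\end{abstract}

\maketitle

\section{Introduction}

Among domains of given volume, the ball has the lowest first Dirichlet
eigenvalue. By the work of Bossel~\cite{Bossel} and Daners~\cite{Daners}, the
same is true for Robin conditions with a positive parameter. For a negative
parameter the natural question is one of maximisation, and
Bareket~\cite{Bareket} proposed in 1977 that the answer should once more be the
ball. Freitas and Krej\v{c}i\v{r}\'{\i}k~\cite{FK} disproved this by showing
that spherical shells do better when the parameter is large and negative.
Their example raised the question of what the maximiser actually is.

To state the problem, let $\Omega\subset\Real^d$ be a bounded Lipschitz domain
with outer unit normal~$n$, let $\alpha<0$, and denote by
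$\lambda_1^\alpha(\Omega)$ the lowest eigenvalue of
\[
 -\Delta u=\lambda u\quad\text{in }\Omega,\qquad
 \frac{\partial u}{\partial n}+\alpha u=0\quad\text{on }\partial\Omega .
\]
Given $V>0$, we consider
\begin{equation}\label{sup}
 \sup_{|\Omega|=V}\lambda_1^\alpha(\Omega).
\end{equation}
By a \emph{shell} we mean the region between two concentric spheres. The
following was put forward in~\cite{FK} and supported numerically
in~\cite{AFK}.

\begin{Conjecture}\label{Conj}
The supremum~\eqref{sup} is attained by a ball when $\alpha$ lies above a
critical value, and by a shell when $\alpha$ lies below it.
\end{Conjecture}

Progress so far has mostly concerned the ball. It is a local
maximiser~\cite{FNT}. For small $|\alpha|$ it is the maximiser among planar
domains~\cite{FK} and among convex domains in any dimension~\cite{GKP}. Dai,
Sun and Zhang~\cite{DSZ} recently found the exact range of $\alpha$ in which
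the disk is optimal, by a computer-assisted argument. If the perimeter is
prescribed instead of the volume, the ball is optimal for all $\alpha<0$; this
was proved in the plane in~\cite{AFK}, for convex sets in~\cite{BFNT}, and in
general by Zhao~\cite{Zhao}. Bucur and Cito~\cite{BC} showed that a relaxed
version of~\eqref{sup} has a solution among measurable sets. None of these
results identifies a maximiser once the ball has ceased to be one.

We solve the problem for all values of the parameter, provided that the
dimension is large. No assumption is made on the shape or topology of the
competitors.

\begin{Theorem}[Balls and shells]\label{main}
There exists $d_0$ such that, for all $d\ge d_0$, $\alpha<0$ and $V>0$, the
supremum~\eqref{sup} over bounded Lipschitz domains is attained, and every
maximiser is a ball or a shell.
\end{Theorem}

The optimal radii are found by minimising an explicit function of one
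variable, see~\eqref{Vstar}. An analysis of this function gives the rest of
the conjecture.

\begin{Corollary}[Critical parameter]\label{crit}
Conjecture~\ref{Conj} holds for $d\ge d_0$. More precisely, there is
$\alpha_*=\alpha_*(d,V)<0$ such that the ball is the only maximiser for
$\alpha\in(\alpha_*,0)$, the ball and a shell are both maximisers for
$\alpha=\alpha_*$, and all maximisers are shells for $\alpha<\alpha_*$.
\end{Corollary}

The value of $d_0$ given by the proof is very large, and we do not settle the
conjecture in lower dimensions.

Like~\cite{FK}, we start from the method of Payne and Weinberger~\cite{PW},
which uses test functions depending on the distance to an outer boundary.
Like~\cite{Zhao}, we take this to be the boundary of a minimising hull
of~$\Omega$. Used alone, the method treats the isoperimetric deficit of the
hull as a hole which costs nothing, and it is not sharp in the range where
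shells are optimal. We remove this loss by showing that the deficit forces an
excess of total mean curvature. Separately, we show that the best hole of given
volume is a ball. The third difficulty is that a hole may be joined to the
exterior by channels, so that it cannot be defined topologically. We define it
by its depth inside the hull and show that the channels pay for the boundary
they remove. The outer and inner test functions are joined through the
constraint that both be at least~$1$; an obstacle of this kind is also used in
the plane in~\cite{DSZ}.

The paper is organised as follows. Section~\ref{Sec.pre} collects facts about
sets of finite perimeter, and Section~\ref{Sec.rad} treats the radial problem.
The inequality for holes is proved in Section~\ref{Sec.hole} and the refined
Minkowski inequality in Section~\ref{Sec.Mink}. They are combined in
Section~\ref{Sec.bound}.

\section{Preliminaries}\label{Sec.pre}

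Throughout, $d$ is large and $m:=d-1$. The letters $C,c$ denote positive
absolute constants; in particular, they do not depend on~$d$. We write $B_\rho$
for the ball of radius $\rho$ centred at the origin.

Sets of finite perimeter~\cite{Maggi} are identified with their points of
density one. We write $P(E)$ for the perimeter and
$P(E;f):=\int_{\partial^*E}f$. For $f\ge0$ we have the submodularity
\begin{equation}\label{submod}
 P(E\cup F;f)+P(E\cap F;f)\le P(E;f)+P(F;f).
\end{equation}
Let $r_P(E)$ and $r_V(E)$ be the radii of the balls having the same perimeter
and the same volume as~$E$. The isoperimetric inequality gives $r_V\le r_P$ and
\begin{equation}\label{iso}
 d\,|E|\le P(E)\,r_V(E).
\end{equation}
We put $D_E:=\dist(\cdot,\Real^d\setminus E)$ and $E_t:=\{D_E>t\}$. Volume
and perimeter of the parallel sets are related by
$|E\setminus E_t|=\int_0^tP(E_{t'})\,dt'$ when $E$ is open.

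\begin{Lemma}\label{weight}
Let $E\subset F$ have finite perimeter, with $|F\setminus E|<\infty$, and let
$f\ge0$ be bounded and Lipschitz. For $\mu\in\Real$, consider
$P(S)-\mu|S\setminus E|$ on the sets $E\subset S\subset F$.
\begin{enumerate}
\item[(a)] If $F$ is a minimiser, then
$P(F;f)\le P(E;f)+\int_{F\setminus E}(|\nabla f|+\mu f)$.
\item[(b)] If $E$ is a minimiser, then
$P(E;f)\le P(F;f)+\int_{F\setminus E}(|\nabla f|-\mu f)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Take $S=E\cup(F\cap\{f<t\})$ in (a) and $S=E\cup(F\cap\{f>t\})$ in (b), cancel
the common part of the boundaries, and integrate over $t>0$ by the co-area
formula. (Compare \cite[Lem.~3.2]{Zhao}.)
\end{proof}

\subsection*{One-sided minimisers}
We call $E$ \emph{locally $\mu$-minimising} if
\begin{equation}\label{outmin}
 P(F)\ge P(E)+\mu|F\setminus E|
\end{equation}
for all $F\supset E$ with $|F\setminus E|$ sufficiently small. Such a set is
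open and satisfies the standard density estimate
\begin{equation}\label{density}
 |(x+B_\rho)\setminus E|\ge c_d\,\rho^d
 \qquad(x\notin E,\ \rho\text{ small}),
\end{equation}
see for instance~\cite{CN}. By~\eqref{submod}, inequality~\eqref{outmin} can be
written as $P(F)\ge P(F\cap E)+\mu|F\setminus E|$, where $F$ need not
contain~$E$. In this form it is stable under countable intersections. Up to a
null set, $E_t$ is a countable intersection of translates of~$E$
(cf.~\cite[Lem.~2.1]{Zhao}), so $E_t$ inherits the property.

For $0\le\nu\le d/(4r_P(E))$, a set $E$ of finite volume is
\emph{$\nu$-minimising} if~\eqref{outmin} holds with $\mu=\nu$ for all
$F\supset E$ of finite volume with $P(F)\le2P(E)$. It then holds whenever
$r_P(F)\le2r_P(E)$, because $\nu|F|\le P(F)/2$ for such $F$ by~\eqref{iso}.
The intersection argument gives
\begin{equation}\label{erode}
 P(F)\ge P(E_t)+\nu|F\setminus E_t|
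 \qquad\text{if } F\supset E_t,\ P(F)\le3P(E).
\end{equation}
Hence $E_t$ is $\nu$-minimising, and $P(E_t)$ is non-increasing and
right-continuous in $t\ge0$. A $0$-minimising set satisfies~\eqref{density} for
all~$\rho$, and its intersection with a convex set is again $0$-minimising.

If $\nu\,r_P(Z)\le d/5$, a \emph{$\nu$-hull} of $Z$ is a minimiser of
$P(F)-\nu|F|$ among the sets $F\supset Z$ of finite volume with
$r_P(F)\le2r_P(Z)$. On this class the functional is at least $P(F)/2$. If
$F^j$ is a minimising sequence with summable errors, \eqref{submod} shows that
the increasing sets $\bigcap_{j\ge i}F^j$ form another one, and their union is
a minimiser. A $\nu$-hull is $\nu$-minimising and has perimeter at
most~$2P(Z)$. If $Z$ is bounded, so is its hull, by the density estimates away
from~$Z$.

\subsection*{Mean curvature}
Mean curvature will mean the sum of the principal curvatures, positive for
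balls. For an open set $E$ we write $H_E\ge\mu$ if every smooth set touching
$\partial E$ locally from inside has mean curvature at least $\mu$ at the
contact point. We use three standard facts (cf.~\cite{CC}) for sets
satisfying~\eqref{density}.
\begin{enumerate}
\item[(H1)] If $H_E\ge\mu$ fails, then~\eqref{outmin} fails for sets
$F\supset E$ with arbitrarily small $|F\setminus E|>0$.
\item[(H2)] If $H_E\ge\mu$, then $-\Delta D_E\ge\mu/(1-\mu D_E/m)$ in $E$ in
the sense of distributions.
\item[(H3)] If $E$ is $0$-minimising and $-\Delta D_E\ge\mu$ in $E_{t_0}$, then
$P(F)-\mu|F|\ge P(E_t)-\mu|E_t|$ whenever $E_t\subset F\subset E_{t'}$ with
$t'>t_0$.
\end{enumerate}
For (H1), push the touching set slightly across $\partial E$ and apply the
divergence theorem to the normals of its translates. For (H2), note that if a
smooth function touches $D_E$ from below at $x$, then its superlevel set through
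$x$, enlarged by the distance $D_E(x)$, touches $\partial E$ from inside. This
gives the inequality in the viscosity sense, and hence in distributions.
Fact~(H3) is the divergence theorem for~$\nabla D_E$.

The next lemma is a weak form of Minkowski's inequality. For hulls it is
\cite[Prop.~2.4]{Zhao}. We deduce it from \cite[Thm.~1.1]{AFM}, which states
that a smooth bounded open set $Z$ with $0$-hull $Z^*$ satisfies
$\int_{\partial Z}|H|\ge mP(Z^*)/r_P(Z^*)$.

\begin{Lemma}\label{Mink}
If $E$ is $0$-minimising, then $r_P(E_t)\le(r_P(E)-t)_+$.
\end{Lemma}
\begin{proof}
Intersecting with large balls, we may assume $E$ bounded. Let $D^\eps$ be a
mollification of $D:=D_E$ at scale~$\eps$. The mean curvature of its superlevel
sets satisfies $H|\nabla D^\eps|=-\Delta D^\eps+\partial_n^2D^\eps$. Since $D$ is
locally semiconcave in $E$, the Hessians $\nabla^2D^\eps$ are locally uniformly
bounded above. They converge almost everywhere, and in the limit
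$\partial_n^2D=0$ and $-\Delta D\ge0$. By dominated convergence,
$|H||\nabla D^\eps|\le-\Delta D^\eps+o(1)$ in $L^1_{\rm loc}(E)$.

Multiply by $\chi(D^\eps)$, where $0\le\chi\in C_c^\infty(0,\infty)$, and
integrate. Applying the quoted inequality to
$\{D^\eps>t\}\supset E_{t+\eps}$ and letting $\eps\to0$, we get
\[
 \int\chi(t)\,\frac{mP(E_t)}{r_P(E_t)}\,dt\le\int\chi'(t)P(E_t)\,dt .
\]
So the non-increasing function $r_P(E_t)$ has derivative at most $-1$ almost
everywhere, as long as it is positive.
\end{proof}

\section{Balls and spherical shells}\label{Sec.rad}

Put $\beta:=-\alpha$. The test function $e^{\beta x_1}$ and the divergence
theorem show that $\lambda_1^\alpha(\Omega)<-\beta^2$. It is convenient to
prescribe the eigenvalue $-k^2$, with $k>\beta$, and to minimise the volume.
We set
\[
 a:=k^2-\beta^2,\qquad T:=\frac1k\operatorname{artanh}\frac\beta k,\qquad
 \en(U):=|\nabla U|^2+k^2U^2 .
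\]
Since $e^{2kT}=1+2\beta/(k-\beta)$, Bernoulli's inequality gives the second of
the bounds
\begin{equation}\label{T}
 T\ge\beta/k^2,\qquad e^{2\beta T}\le1+4\beta^2/a .
\end{equation}

\subsection*{The radial family}
For $r\ge0$, let $u=u_r(\rho)$ solve $u''+mu'/\rho=k^2u$ with $u(r)=1$ and
$u'(r)=0$. Then $X:=u'/u$ satisfies
\begin{equation}\label{Riccati}
 X'=k^2-X^2-mX/\rho,\qquad(\rho^mu^2X')'=m\rho^{m-2}u^2X .
\end{equation}
Hence $X'>0$. Moreover, $X\to k$ at infinity, and $X\to-\infty$ at the origin if
$r>0$. Define $r_\pm$ by $X(r_\pm)=\pm\beta$, with $r_-:=0$ if $r=0$, and let $R$
be the value of $r_+$ at $r=0$. The sets
$A(r):=B_{r_+}\setminus\overline{B_{r_-}}$, with $A(0)=B_R$, are exactly the balls
and shells with first eigenvalue~$-k^2$. Put
\begin{equation}\label{Vstar}
 V_+(r):=|B_{r_+}|-|B_r|,\quad V_-(r):=|B_r|-|B_{r_-}|,\quad
 V_*:=\min_{r\ge0}|A(r)| .
\end{equation}
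By~\eqref{Riccati}, $r-r_-\le T\le r_+-r$. Thus $V_-\le V_+$ and
$|A(r)|\to\infty$ as $r\to\infty$, so the minimum exists. Each $A(r)$ shrinks
strictly as $k$ increases. Consequently $V_*$ decreases continuously and
strictly from $\infty$ to $0$ as $k$ runs over $(\beta,\infty)$.

Let $\Lambda_\pm(r):=(u^2X')(r_\pm)=u(r_\pm)^2(a\mp\beta m/r_\pm)$. The quantity
$\rho^mu^2\partial_rX$ does not depend on $\rho$ and equals $-k^2r^m$. Therefore
\begin{equation}\label{dr}
 \frac{d|B_{r_\pm}|}{d|B_r|}=\frac{k^2}{\Lambda_\pm}.
\end{equation}
Taking $Y=-X$ as the variable in~\eqref{Riccati}, we find
\[
 \log\frac{\Lambda_-}{k^2}=\int_0^\beta\frac mz\Big(1+\frac Yz\Big)dY,
 \qquad z:=\rho\,(k^2-Y^2)+mY .
\]
For fixed $Y$, the radius $\rho$ increases with~$r$. So $\Lambda_->k^2$, and
$\Lambda_-$ is strictly decreasing. We define an increasing function $\vartheta$
on $[0,\infty)$ by
\begin{equation}\label{theta}
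 \vartheta(|B_{r_-}|):=V_-(r),\qquad\text{so that}\qquad
 k^2\vartheta'(|B_{r_-}|)=\Lambda_-(r)-k^2 .
\end{equation}

\subsection*{Estimates uniform in the dimension}
\begin{Lemma}\label{ball}
For $r=0$ the function $X(\rho)/\rho$ is decreasing. Moreover,
\begin{equation}\label{aR}
 0<aR-m\beta\le\frac{m\beta}{m+\beta R},\qquad\text{so that}\qquad
 \frac mR\le\frac a\beta\le\frac dR,
\end{equation}
and
\begin{equation}\label{Vbound}
 V_*\le C\,d\,T\,P(B_R).
\end{equation}
\end{Lemma}
\begin{proof}
For $r=0$ put $h:=\rho X'/X$ and $b:=\rho X$. Then
\[
 \rho h'=m-(m-1+2b)h-h^2,\qquad \rho b'=b(1+h).
\]
Near the origin, $h=1-2b/(m+3)+o(b)<m/(m+b)$. At a first point where
$h=m/(m+b)$, the operator $\rho\,\partial_\rho$ applied to the difference of the
two sides would give $-hb(m+b-2-h)/(m+b)<0$, which is impossible. Thus
$h\le m/(m+b)\le1$. This proves the first claim and, at $\rho=R$,
also~\eqref{aR}.

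If $dT\ge R/m$, then \eqref{Vbound} follows from $V_*\le|B_R|$. Otherwise take
$r=Rd/m$. By~\eqref{aR}, $X'\ge(k^2-X^2)/d$ on $(r,r_+)$. Hence
$r_+-r\le dT\le R/m$ and $V_*\le2V_+(r)\le2e^2dT\,P(B_R)$.
\end{proof}

\section{An isoperimetric inequality for holes}\label{Sec.hole}

Let $K$ be a bounded set of finite perimeter. Denote by $\mathcal W$ the class
of Lipschitz functions $W\ge1$ on $\Real^d$ which equal $1$ at distance $T$ or
more from~$K$. For $S\subset K$ put
\[
 I(S,W):=\beta P(S;W^2)-\int_{\Real^d\setminus S}(\en(W)-k^2),\qquad
 I(S):=\sup_{W\in\mathcal W}I(S,W).
\]

\begin{Proposition}\label{hole}
We have $I(K)\ge k^2\vartheta(|K|)$.
\end{Proposition}

\begin{proof}
The functional $I$ is lower semicontinuous in $L^1$, and $I(S)\ge\beta P(S)$.
Hence $I(S)-k^2\vartheta(|S|)$ has a minimiser $S\subset K$. Suppose that the
minimum is negative. Then $|S|>0$.

\smallskip\emph{Step 1: a barrier.}
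Let $Z\subset K$ have positive measure. Assume that $E:=\Real^d\setminus Z$ is
locally $\mu$-minimising for some $\mu\in\Real$, and that $H_E\ge-m/r_-$ for some
$r>0$. Put
\[
 w:=u_r(\min\{r_-+D_E,r\})\in\mathcal W,\qquad O:=\{0<D_E<r-r_-\}.
\]
By (H2), $-\Delta w+k^2w\le0$ in $O$. Multiply by a Lipschitz function $g\ge0$
and integrate by parts over $O\cap E_t$. Lemma~\ref{weight}(b) gives
$\limsup_{t\to0}P(E_t;g)\le P(E;g)$, so that
\begin{equation}\label{subsol}
 \int_O(\nabla w\cdot\nabla g+k^2wg)\le\beta P(Z;wg).
\end{equation}
The choice $g=w$ yields
\begin{equation}\label{thick}
 I(Z)\ge k^2|O|.
\end{equation}
Given $W\in\mathcal W$, let $\tilde w:=\min\{W,w\}$ and
$g:=(w^2-\tilde w^2)/w$. Picone's inequality
$\en(w)-\en(\tilde w)\le\nabla w\cdot\nabla g+k^2wg$ and~\eqref{subsol} give
$I(Z,\tilde w)\le I(Z,w)$. Equivalently, $I(Z,\max\{W,w\})\ge I(Z,W)$. Thus
$I(Z)$ may be computed using only functions $W\ge w$.

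\smallskip\emph{Step 2: the largest curvature.}
Define $r$ by $|B_{r_-}|=|S|$, and let
\[
 \mu_0:=\lim_{\delta\to0}\ \sup\Big\{\frac{P(S)-P(Z)}{|S\setminus Z|}:
 Z\subset S,\ 0<|S\setminus Z|\le\delta\Big\}.
\]
If $\mu_0\le m/r_-$, then Step~1 applies to $S$ by (H1). Inequality
\eqref{thick} and the Brunn--Minkowski inequality then give
$I(S)\ge k^2V_-(r)=k^2\vartheta(|S|)$, contrary to our assumption. Hence
$\mu_0>m/r_-$.

\smallskip\emph{Step 3: removing the most curved part.}
Let $0<\mu<\mu_0$, and let $\Gamma$ be a function with $\Gamma(0)=0$ and
$\Gamma'\ge\mu$. Let $Z$ minimise $P(Z)+\Gamma(v)$ among the subsets of $S$ with
$v:=|S\setminus Z|\le\delta$. Lemma~\ref{weight}(a), applied to the complements
with $-\mu$ in place of~$\mu$, gives
\[
 P(Z;W^2)\le P(S;W^2)+\int_{S\setminus Z}(2W|\nabla W|-\mu W^2).
\]
Since $\en(W)-2\beta W|\nabla W|\ge aW^2$, it follows that
\begin{equation}\label{gain}
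 I(S,W)-I(Z,W)\ge\int_{S\setminus Z}\big((a+\beta\mu)W^2-k^2\big).
\end{equation}
On the other hand, by the minimality of $S$ and~\eqref{theta},
\begin{equation}\label{loss}
 I(S)-I(Z)\le(\Lambda_-(r)-k^2+o(1))\,v\qquad(\delta\to0).
\end{equation}
For $\Gamma(v)=\mu v$ we have $v>0$, and these inequalities give
$a+\beta\mu\le\Lambda_-(r)$. So $\mu_0$ is finite.

Now let $\mu=\mu_0-\eps$, and take $\delta$ so small that the supremum
defining $\mu_0$ is less than $\mu_0+\eps$. Choose a subset of $S$ for which the
quotient exceeds $\mu$ and the removed volume $v_1$ is less than~$\delta/2$. Let
$\Gamma$ have slope $\mu$ on $[0,v_1]$ and slope $\mu_0+3\eps$ afterwards. The
minimiser satisfies $P(Z)+\Gamma(v)<P(S)$. Hence $v>0$ and
$\Gamma(v)<(\mu_0+\eps)v$, which forces $v<2v_1<\delta$. The complement of $Z$ is
therefore locally $(-\mu_0-3\eps)$-minimising.

By Step~1 we may assume in~\eqref{gain} that $W\ge w$, where $w$ is the barrier
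with parameter $r'$ given by $r'_-=m/(\mu_0+3\eps)$. By~\eqref{density} for the
complement of $S$, the distance to $Z$ tends to zero uniformly on $S$ as
$\delta\to0$. So~\eqref{gain} and~\eqref{loss} give
$(a+\beta\mu)\,u_{r'}(r'_-)^2\le\Lambda_-(r)$. Letting $\eps\to0$, we obtain
$\Lambda_-(r')\le\Lambda_-(r)$ with $r'_-=m/\mu_0<r_-$. This contradicts the strict
monotonicity of~$\Lambda_-$.
\end{proof}

\section{A Minkowski inequality with remainder}\label{Sec.Mink}

For $s>0$ we set
\begin{gather*}
 M_s(E):=\frac2{s^2}\int_0^s\big(P(E)-P(E_t)\big)dt
 =\frac2{s^2}\big(sP(E)-|E\setminus E_s|\big),\\
 \xi(E):=\min\Big\{\log\frac{r_P(E)}{r_V(E)},\frac1m\Big\}.
\end{gather*}
For smooth $E$, the quantity $M_s(E)$ tends to $\int_{\partial E}H$ as $s\to0$.
Lemma~\ref{Mink} gives
\begin{equation}\label{Ms}
 M_s(E)\ge M_s(B_{r_P(E)})\qquad\text{for $0$-minimising }E.
\end{equation}
Note that $M_s(B_\rho)$ increases with $\rho$, while $M_s(B_\rho)/P(B_\rho)$
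decreases with $\rho$ and tends to $m/\rho$ as $s\to0$. Let $\mathcal C$ be the
class of sets $E$ of positive volume which are $\nu$-minimising with
$\nu=m/(16\,r_P(E))$.

\begin{Proposition}\label{Bonn}
If $d$ is large enough, then every $E\in\mathcal C$ satisfies
\[
 \liminf_{s\to0}M_s(E)\ge\frac{mP(E)}{r_P(E)}\,e^{3\xi(E)} .
\]
\end{Proposition}

We argue by contradiction. We let a counterexample grow where its mean
curvature is smallest, until this curvature is almost constant. Minkowski's
integral formula then shows that the deficit $\xi$ is too small. Put
\[
 \Phi(E):=3\xi(E)-\log\frac{r_P(E)M_s(E)}{mP(E)},
\]
and suppose that $\Phi(E^0)\ge2\delta>0$ for some $E^0\in\mathcal C$ and
arbitrarily small~$s$. Below, $o(1)$ denotes quantities which tend to zero with
$s$ at a rate depending only on $d$, $\delta$ and~$E^0$.

\subsection*{Step 1: a maximal counterexample}
We use the ordering argument of Brezis and Browder~\cite{BB}. Let
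$\Psi:=\Phi-\delta\log P$. Call $F\in\mathcal C$ a \emph{successor} of $E$ if
$F\supset E$ and $\Psi(F)\ge\Psi(E)$. By~\eqref{Ms}, $\Phi\le3\xi+o(1)$ on the
successors of $E^0$, so their perimeters and volumes are bounded. Choose
inductively a successor $E^{j}$ of $E^{j-1}$ whose volume is within $1/j$ of the
supremum over all such successors, and let $E:=\bigcup E^j$.

Lower semicontinuity and the minimising property give $P(E^j)\uparrow P(E)$ and
$E\in\mathcal C$. By~\eqref{density}, $E_{s+\eps}\subset E^j_s\subset E_s$ for each
$\eps>0$ and large $j$. Hence $\Psi(E^j)\to\Psi(E)$. Thus $E$ is a successor of
every $E^j$, and it has no successor of larger volume.

Since $P(E)\ge P(E^0)$, we have $\Phi(E)\ge2\delta$. Rescale so that $r_P(E)=1$;
the rescaled $s$ is still $o(1)$. Write $P:=P(E)$, $M:=M_s(E)$ and
$y:=m\,\xi(E)$. Then
\begin{equation}\label{basic}
 \frac{m\delta}3\le y\le1,\qquad m-o(1)\le\frac MP\le m+4y,\qquad
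 d\,|E|\le e^{-y}P .
\end{equation}
In particular, terms $o(1)$ can be absorbed by~$y$.

\subsection*{Step 2: a lower bound on the mean curvature}
We claim that
\begin{equation}\label{pinch}
 H_E\ge m-Cy .
\end{equation}
Let $\mu$ be the largest number with $H_E\ge\mu$. By (H1), $\mu\ge\nu:=m/16$, and
we may assume $\mu<m$. For small $\eps>0$, use (H1) with $\mu+\eps$ to enlarge $E$
by a volume at most $\eps$, and let $F$ be a $\nu$-hull of the result. Then
$F\in\mathcal C$. The numbers $v:=|F\setminus E|>0$ and $q:=P(F)-P$ satisfy
\[
 \nu v\le q\le\min\{(\mu+\eps)v,\ \nu v+m\eps,\ P+2m\eps\}.
\]
By Step~1,
\begin{equation}\label{max}
 3\big(\xi(F)-\xi(E)\big)-\frac{M_s(F)-M}{M}
 +\Big(1-\frac1m-\delta\Big)\log\Big(1+\frac qP\Big)<0 .
\end{equation}
The function $g(t):=|F_t\setminus E_t|$ satisfies
$g'=P(E_t)-P(F_t)\le-\nu g$ by~\eqref{erode}, and
\[
 M_s(F)-M=\frac2{s^2}\big(sq-v+g(s)\big).
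\]
We now let $\eps\to0$ with $s$ fixed, denoting the errors by $o_\eps(1)$.

Suppose first that $v$ stays away from zero along a sequence. Then
$q=\nu v+o_\eps(1)$, and $g(s)\le ve^{-\nu s}$ gives
$M_s(F)-M\le\nu q+o_\eps(1)$. Also, $\xi$ is a non-increasing function of the
ratio $|F|/|B_{r_P(F)}|$ with Lipschitz constant $C/d$, and this ratio exceeds
that of $E$ by at most $dv/P$. So $\xi(F)-\xi(E)\ge-Cv/P$. As $\delta\le3/m$, the
left side of~\eqref{max} is at least
$(\frac12-\frac1{15}-\frac Cm)\,q/P+o_\eps(1)>0$, a contradiction.

Hence $v\to0$. By~\eqref{density}, $F_t\subset E_{t-o_\eps(1)}$. So (H2) and (H3)
give $g(s)\le v\,((1-\mu s/m)^m+o_\eps(1))$, and therefore
\[
 M_s(F)-M\le\frac2s(q-\mu v)+\frac{m-1}m\,\mu^2v+o_\eps(1)\,v .
\]
To first order, $\log(r_P/r_V)$ changes by $q/(mP)-v/(d|E|)$. If $\xi$ changes at
all for arbitrarily small $\eps$, then $P/(d|E|)=e^{d\xi(E)}\le1+Cy$. In any case,
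\[
 \xi(F)-\xi(E)\ge-\frac vP\Big(Cy+1-\frac q{mv}+o_\eps(1)\Big).
\]
Insert these bounds in~\eqref{max}. Because $s$ is small, the resulting
expression decreases in $q$, so we may replace $q$ by $(\mu+\eps)v$. Dividing by
$v/P$ and letting $\eps\to0$, we obtain
\[
 \frac{m-1}m\,\mu\Big(1-\frac{\mu P}M\Big)
 \le Cy+3\Big(1-\frac\mu m\Big)+\delta\mu .
\]
By~\eqref{basic}, the left side is at least $(m-\mu)/32-o(1)$, and
$\delta\mu\le3y$. This proves~\eqref{pinch}.

\subsection*{Step 3: concentration}
Define a measure by $\pi(Z):=|Z\cap(E\setminus E_s)|/(sP)$. Its mass is $1-o(1)$.
We claim that
\begin{equation}\label{conc}
 \text{at most $C$ balls of radius $C\sqrt d\log d$ carry all but $y/16$ of the
 mass of $\pi$.}
\end{equation}
We need three observations. First, $\pi(Z)\le P(E\cap Z)/P$ for convex $Z$,
because $E\cap Z$ is $0$-minimising. Second, the proportion of unit vectors
$\omega$ with $|z\cdot\omega|\le h$ is at most $Ch\sqrt d/|z|$. Third, for almost
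every $t$, the two pieces $E^\pm:=E\cap\{\pm(x\cdot\omega-t)>0\}$ satisfy
\begin{equation}\label{cut}
 M_s(E^+)+M_s(E^-)
 =M+\frac2{s^2}\Big(2s\,\mathcal A(t)-|E_s\cap\{|x\cdot\omega-t|<s\}|\Big),
\end{equation}
where $\mathcal A(t)$ is the area of the section. Let $y_0$ be a small absolute
constant.

\smallskip\emph{The case $y\le y_0$.}
Fix $\omega$, and choose $t_j$ with $\pi\{x\cdot\omega>t_j\}=2^{-j}$ for $j\ge1$.
Put $\kappa_j:=m(2^{j/m}-1)\ge j\log2$. We show that
$t_{j+1}-t_j\le16/\kappa_j$ as long as $2^{-j}\ge y/1000$.

If not, average~\eqref{cut} against a smooth probability density which is
bounded by $\kappa_j/8$ and supported inside a subinterval of $(t_j,t_{j+1})$ of
length $16/\kappa_j$. With $E$ in place of $E_s$, the last term would average to
$o(1)P$. So the average of the right side is at most
\[
 M+4P\cdot\frac{\kappa_j}8\cdot2^{-j-1}+o(1)P .
\]
For these $t$ we have $p:=\pi\{x\cdot\omega>t\}\in[2^{-j-1},2^{-j}]$.
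By~\eqref{Ms} and the first observation, the left side is at least
\[
 mP\big(p^{1-1/m}+1-p-o(1)\big)\ge P\big(m+2^{-j-1}\kappa_j-o(1)\big).
\]
Thus $2^{-j-2}\kappa_j\le5y$ by~\eqref{basic}. If $y_0$ is small, this is
incompatible with $2^{-j}\ge y/1000$.

Now $\sum_j1/\kappa_j\le C\log d$. Arguing in the same way for $-\omega$, we see
that a slab of width $C\log d$ orthogonal to $\omega$ carries all but $y/500$ of
the mass. Hence
$(\pi\otimes\pi)\{|(x-x')\cdot\omega|>C\log d\}\le y/250$ for every~$\omega$.
Averaging over $\omega$ gives
$(\pi\otimes\pi)\{|x-x'|>C\sqrt d\log d\}\le y/125$. So~\eqref{conc} holds with a
single ball.

\smallskip\emph{The case $y\ge y_0$.}
Fix $\omega$ and cut $E$ along the hyperplanes $x\cdot\omega\in t+\mathbb Z$ into
pieces~$E^{(i)}$. Each cut contributes as in~\eqref{cut}. Averaging over
$t\in(0,1)$, we find a value of $t$ with
\[
 \sum_iM_s(E^{(i)})\le M+4P\le(m+8)P .
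\]
By~\eqref{Ms}, $M_s(E^{(i)})\ge(m-o(1))P(E^{(i)})$ for every piece, and $m$ can be
replaced by $m+\log(1/p)$ if $P(E^{(i)})\le pP$. Also
$\sum_iP(E^{(i)})\ge P$. So these light pieces have total perimeter at most
$9P/\log(1/p)$, and there are at most $2/p$ other pieces. For a suitable
absolute constant $p$, at most $2/p$ slabs of unit width therefore carry all but
$y_0/32$ of the mass.

Consequently, any set $Z$ with $\pi(Z)\ge y_0/16$ meets one of these slabs in
mass at least~$c$. This holds for every~$\omega$. Averaging over $\omega$, the
pairs in $Z\times Z$ at distance at most $C\sqrt d$ have mass at least $c^2/2$.
So some ball of radius $C\sqrt d$ meets $Z$ in mass at least $c^2/2$. Choosing
such balls successively, with $Z$ the set not yet covered, proves~\eqref{conc}.

\subsection*{Step 4: Minkowski's formula}
Let $z_i$ be the centres and $\ell$ the radius of the balls in~\eqref{conc}. If
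two centres are within $4\ell$ of each other, discard one and replace $\ell$
by~$5\ell$. After at most $C$ steps the doubled balls are disjoint, and still
$\ell\le C\sqrt d\log d$. Let $O$ be the uncovered set, and put
\[
 Y(x):=\sum_i\chi(|x-z_i|/\ell)\,(x-z_i),
\]
where $\chi$ is smooth and non-increasing, $\chi=1$ on $[0,1]$ and $\chi=0$ on
$[2,\infty)$. Then $|Y|\le2\ell$ and $\dive Y\le d$. The tangential divergence of
$Y$ along any hyperplane equals $m$ outside $O$ and is at least $-m$ in~$O$.

Let $\mu:=m-Cy>0$ as in~\eqref{pinch}, and $\Pi(t):=P(E_t)-\mu|E_t|$. By (H2) and
(H3), $\Pi$ is non-increasing. For small $h>0$, the image of $E_t$ under
$\mathrm{id}-hY$ lies between $E_{t+2\ell h}$ and $E_{t-2\ell h}$. Compare it with
$E_{t+2\ell h}$ by (H3), and use the first variation of perimeter and volume.
For almost every $t$ this gives
\[
 -2\ell\,\Pi'(t)\ge mP(E_t)-2mP(E_t;1_O)-\mu d\,|E| .
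\]
Multiply by $2(s-t)/s^2$ and integrate over $(0,s)$. By~\eqref{basic}
and~\eqref{conc},
\[
 2\ell\,\big(M/P-\mu+o(1)\big)\ge m\big(1-4\pi(O)-e^{-y}-o(1)\big)\ge my/4 .
\]
The left side is at most $C\ell y$. Thus $m\le C\sqrt d\log d$, which is false for
large~$d$. Proposition~\ref{Bonn} is proved.\hfill\qed

\medskip
We shall use the following consequence, which improves on Lemma~\ref{Mink}.

\begin{Proposition}\label{decay}
Let $L$ be $\nu$-minimising with $\nu\,r_P(L)\ge m/8$, and put
$\rho_L:=\max\{r_V(L),e^{-1/m}r_P(L)\}$. Then
\[
 P(L_t)\le P(L)\,(1-t/\rho_L)_+^m\qquad(t\ge0).
\]
\end{Proposition}
\begin{proof}
Normalise $r_P(L)=1$. Put $p:=r_P(L_t)$, $v:=r_V(L_t)$ and
\[
 f(t):=p-(\rho_L-t),\qquad g(t):=\rho_L-t-v .
\]
We must show that $f(t)\le f(0)(1-t/\rho_L)$ for $t\le\rho_L$. We have
$0\le f(0)\le1/m$. By Lemma~\ref{Mink}, $f$ is non-increasing while it is
positive, and once it is non-positive it remains so.

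Consider the times $t\le2/5$ at which $f>0$. There $p\ge1/2$, so
$L_t\in\mathcal C$, and Proposition~\ref{Bonn} gives $p'\le-e^{3\xi(L_t)}$ almost
everywhere. Also $v'=-(p/v)^m$, so $g$ is non-negative and non-decreasing. Since
$\log(p/v)\ge p-v=f+g$, we get
\[
 f'\le-3\min\{f+g,1/m\},\qquad g'\ge mf .
\]
The first inequality gives $f(t)\le f(0)e^{-3t}\le f(0)(1-t/\rho_L)$ at these
times. If $f(1/m)>0$, the second gives $g(1/m)\ge f(1/m)$, so that
$f'\le-3f(1/m)$ from then on. Hence $f\le0$ by the time $1/m+1/3<2/5$.
\end{proof}

\section{A sharp bound in high dimensions}\label{Sec.bound}

We now prove the following statement.

\begin{Theorem}\label{volume}
Let $d$ be large enough, and let $\Omega$ be a bounded Lipschitz domain with
$\lambda_1^{-\beta}(\Omega)=-k^2$. Then $|\Omega|\ge V_*$, and equality implies that
$\Omega$ is a translate of some~$A(r)$.
\end{Theorem}

Theorem~\ref{main} follows at once. Indeed, there is a unique $k_V>\beta$ for
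which $V_*=V$. Since $V_*$ decreases strictly in $k$, every domain of volume $V$
has $k\ge k_V$. Equality holds exactly for the translates of the sets $A(r)$
realising the minimum in~\eqref{Vstar}.

For the proof of Theorem~\ref{volume} we assume that $|\Omega|\le V_*$. We know
that
\[
 Q(U):=\int_\Omega\en(U)-\beta P(\Omega;U^2)\ge0
 \qquad\text{for all Lipschitz }U .
\]

\subsection*{From domains to hulls}
A \emph{profile} is a non-constant, non-increasing Lipschitz function $\phi$ on
$[0,\infty)$ which equals $1$ for large~$t$. We write
$\en(\phi)=\phi'^2+k^2\phi^2$ and define a strictly decreasing function
$\tau=\tau_\phi$ by
\[
 k^2\tau(\rho):=\beta\phi(0)^2-\int_0^\infty(\en(\phi)-k^2)(1-t/\rho)_+^m\,dt .
\]
If $P(E_t)\le P(E)(1-t/\rho)_+^m$ for all $t$, the co-area formula gives
\begin{equation}\label{parallel}
 \beta\phi(0)^2P(E)-\int_E\big(\en(\phi\circ D_E)-k^2\big)\ge k^2P(E)\,\tau(\rho).
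\end{equation}
The main examples are $\phi_r(t):=u_r(\max\{r_+-t,r\})$. For these, integration
by parts shows that $P(B_{r_+})\,\tau(r_+)=V_+(r)$. In particular,
$\tau_{\phi_0}(R)=R/d$.

\begin{Lemma}\label{crude}
Let $G$ be a $0$-hull of $\Omega$. Then
\begin{equation}\label{weak}
 |\Omega|\ge P(G)\,\tau_{\phi_0}(r_P(G)),
\end{equation}
and $R\le r_P(G)\le R\,(1+Cd^{-1}\log d)$.
\end{Lemma}
\begin{proof}
Suppose that a profile satisfies
\begin{equation}\label{admissible}
 \beta\zeta(t):=\beta\phi(0)^2-\int_0^t(\en(\phi)-k^2)\le\beta\phi(t)^2
 \qquad(t\ge0).
\end{equation}
Lemma~\ref{weight}(a) with $f=\zeta_+\circ D_G$ shows that $U:=\phi\circ D_G$ obeys
\[
 \beta\phi(0)^2P(G)\le\beta P(\Omega;U^2)+\int_{G\setminus\Omega}(\en(U)-k^2).
\]
Together with $Q(U)\ge0$, Lemma~\ref{Mink} and~\eqref{parallel}, this gives
$|\Omega|\ge P(G)\,\tau_\phi(r_P(G))$.

Take first $\phi=\phi_0$. By~\eqref{Riccati},
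\[
 \beta\zeta(t)=\beta+\big[(u^2-1)X\big](R-t)
 +\int_{R-t}^RX\Big(X-\frac{m(u^2-1)}\rho\Big)d\rho .
\]
Since $X/\rho$ decreases, $u^2-1\ge2\log u\ge\rho X$. So the integral is
non-positive, and~\eqref{admissible} holds because $X\le\beta$. This
proves~\eqref{weak}. If $r_P(G)<R$, then~\eqref{weak} and~\eqref{iso} would give
$|\Omega|>P(G)R/d>|G|$. Hence $r_P(G)\ge R$.

Next, the function $\tanh x-x/\cosh^2x$ increases from $0$ to~$1$. Let $x$ be the
point where it equals $\beta/k$; note that $x>kT$. The profile
$\phi(t):=\cosh((x-kt)_+)$ satisfies~\eqref{admissible}, and
\[
 k^2\tau(\rho)=\int_0^{x/k}2k^2\sinh^2(x-kt)\,\big(1-(1-t/\rho)_+^m\big)\,dt .
\]
Suppose $x\ge2$. Then $\beta\ge k/2$, so $m/R\le2k$ by~\eqref{aR}. Restricting the
integral to $\frac12\le kt\le1$, we get $k^2\tau(\rho)\ge c\,m\cosh^2x/\rho$ for
$\rho\ge R$. Moreover, $\cosh^2x\ge kx/(k-\beta)\ge k^2TR/d$, again
by~\eqref{aR}. Therefore
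\[
 |\Omega|\ge c\,T\,P(G)\,R/r_P(G).
\]
If $x\le2$, then $T\le C\beta/k^2$, and the same bound follows from $Q(1)\ge0$.
Comparison with~\eqref{Vbound} gives $(r_P(G)/R)^{m-1}\le Cd$.
\end{proof}

Let $\nu:=m/(8R)$, let $L$ be a $\nu$-hull of $G$, and put $D:=D_L$. Then
$P(G)\le P(L)\le2P(G)$. So Proposition~\ref{decay} applies to $L$, and
\begin{equation}\label{near}
 \rho_L\le r_P(L)\le R\,(1+Cd^{-1}\log d).
\end{equation}
The set $L$ also minimises $P(S)-\nu|S|$ among the sets $\Omega\subset S\subset L$,
because $P(S\cup G)\le P(S)$ for these.

\subsection*{Holes and channels}
For $\phi=\phi_r$, define $\sigma=\sigma(r)>0$ and $\gamma=\gamma(r)$ by
\[
 4\beta\,\phi(\sigma)^2=a\int_0^\sigma\phi^2,\qquad
 \gamma:=\frac{\beta\,\phi(\sigma)^2}{4\sigma}.
\]
The root $\sigma$ is unique and depends continuously on~$r$. From
$0\le-\phi'/\phi\le\beta$ we get $\sigma\le4\beta/a$ and
$e^{2\beta\sigma}\ge1+8\beta^2/a$. Hence, by~\eqref{T} and~\eqref{aR},
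\begin{equation}\label{sigma}
 T<\sigma\le4R/m,\qquad k^2\phi(\sigma)^2\ge4\gamma .
\end{equation}
We split $L\setminus\Omega$ into a deep part, which plays the role of the hole,
and a shallow part:
\[
 K:=L_\sigma\setminus\Omega,\qquad N:=L\setminus(\Omega\cup L_\sigma).
\]
Let $\gamma_0:=10^5k^2$.

\begin{Proposition}\label{glue}
If $\gamma(r)\ge\gamma_0$, then
\begin{equation}\label{master}
 |\Omega|\ge P(L)\,\tau_{\phi_r}(\rho_L)+\vartheta(|K|)+\frac{\gamma}{2k^2}\,|N| .
\end{equation}
\end{Proposition}
\begin{proof}
Functions of $t$ will be regarded as functions on $\Real^d$ through $t=D$. Write
$X=-\phi'/\phi$. Let $W$ belong to the class $\mathcal W$ associated with~$K$.
Then $W=1$ on $\{D\le\sigma-T\}$.

\smallskip\emph{The test function.}
Put
\begin{gather*}
 \eta:=\min\{2\phi-1,\ 3+6\log\phi\},\qquad \theta:=(\phi^2-\eta)^{1/2},\\
 U^2:=\max\{\phi^2,W^2+\theta^2\}=\phi^2+(W^2-\eta)_+ .
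\end{gather*}
Then $1\le\eta\le\phi^2$. Also $|\eta'|\le18\beta$, since the first branch of the
minimum occurs only for $\phi\le9$. We claim that $\en(\theta)\le\en(\phi)-k^2$. On
the first branch $\theta=\phi-1$, and this is clear. On the second,
$0\le\eta-3\le2\theta$, so
\[
 \theta'^2=X^2\Big(\phi^2+\eta-6+\frac{(\eta-3)^2}{\theta^2}\Big)
 \le\phi'^2+k^2(\eta-2),
\]
which gives the claim. Since $\en(\sqrt{W^2+\theta^2})\le\en(W)+\en(\theta)$ and
$\en(W)\ge k^2$, we conclude that
\begin{equation}\label{bulk}
 \en(U)\le\en(\phi)+\en(W)-k^2 .
\end{equation}

\emph{Sharing the boundary term.}
The function $J(t):=\beta^{-1}\int_0^t(a\phi^2/2-\gamma)$ is concave, and
$J(\sigma)\ge\phi(\sigma)^2$. So $J(t)\ge\phi(\sigma)^2\,t/\sigma$ on $[0,\sigma]$.
Define Lipschitz functions $\zeta$ and $f$ by
\[
 \zeta:=(\phi^2-J)_+,\qquad f:=\big(W^2-\eta+\eta(\sigma)D/\sigma\big)_+
 \qquad\text{on }\{D\le\sigma\},
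\]
and by $\zeta:=0$, $f:=W^2$ on $\{D\ge\sigma\}$. On $\{D\le\sigma\}$ we have
$\zeta+\eta(\sigma)D/\sigma\le\phi^2$. Hence
\begin{equation}\label{share}
 \zeta+f\le U^2
\end{equation}
everywhere. On $\partial L$ we have $\zeta=\phi(0)^2$ and $f=0$. By
Lemma~\ref{weight}(a),
\begin{equation}\label{outer}
 \phi(0)^2P(L)\le P(\Omega;\zeta)+\int_N(|\zeta'|+\nu\zeta).
\end{equation}
Since $L_\sigma$ is $0$-minimising, Lemma~\ref{weight}(b) gives
$P(L_\sigma;f)\le P(L_\sigma\cup N;f)+\int_N|\nabla f|$. Adding~\eqref{submod} for
the sets $L_\sigma$ and $L\setminus\Omega$, and using $P(L;f)=0$, we obtain
\begin{equation}\label{inner}
 P(K;W^2)\le P(\Omega;f)+\int_N|\nabla f| .
\end{equation}

\emph{The balance in $N$.}
Combining \eqref{bulk}--\eqref{inner} with~\eqref{parallel} and
Proposition~\ref{decay}, we get
\begin{equation}\label{QU}
 Q(U)\le k^2|\Omega|-k^2P(L)\,\tau(\rho_L)-I(K,W)-\int_N(b_1+b_2-2k^2),
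\end{equation}
where
\[
 b_1:=\en(\phi)-\beta|\zeta'|-\beta\nu\zeta,\qquad b_2:=\en(W)-\beta|\nabla f| .
\]
By~\eqref{aR}, $\beta\nu\zeta\le a\phi^2/2$. Where $\zeta'<0$ we have
$-\beta\zeta'=2\beta X\phi^2+a\phi^2/2-\gamma$, so
$b_1\ge\phi^2(X-\beta)^2+\gamma$. Elsewhere $\beta|\zeta'|\le\gamma$, so
$b_1\ge k^2\phi^2/2-\gamma\ge\gamma$ by~\eqref{sigma}. Next,
$2\beta W|\nabla W|\le\en(W)$ and $\eta\le2\phi$ give
\[
 b_2\ge-18k^2-\beta\eta(\sigma)/\sigma\ge-18k^2-8\gamma/\phi(\sigma).
\]
Since $\gamma\ge10^5k^2$ and $\phi(\sigma)^2\ge4\cdot10^5$, the last integrand
in~\eqref{QU} is at least $\gamma/2$. The result follows from $Q(U)\ge0$ and
Proposition~\ref{hole}.
\end{proof}

\subsection*{From hulls to shells}
Put $\hat V_r(\rho):=P(B_\rho)\,\tau_{\phi_r}(\rho)$, so that
$\hat V_r(r_+)=V_+(r)$. We need to know how this function behaves beyond~$r_+$.

\begin{Lemma}\label{slope}
On the interval $r_+\le\rho\le r_P(L)$ the following hold.
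\begin{enumerate}
\item[(a)] $\hat V_r(\rho)\ge V_+(r)-\dfrac{\gamma}{12k^2}\,(|B_\rho|-|B_{r_+}|)$.
\item[(b)] If $\gamma(r)=\gamma_0$, or if $r=0$ and $\gamma(0)\le\gamma_0$, then
$\hat V_r$ is strictly increasing.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $w(t):=(1-t/r_+)_+^m$. Since $\rho\le2r_+$, we have
$(1-t/\rho)_+^{m-1}\le w(t/4)$. The function $\en(\phi)-k^2$ is non-increasing and
vanishes for $t\ge r_+-r$, while $\en(\phi)w=(\phi\phi'w)'$ for $t<r_+-r$.
Replacing $t$ by $4t$ and integrating by parts, we find
\begin{align*}
 -k^2\tau'(\rho)&\le\frac{16m}{R^2}\int_0^{r_+-r}t\,\en(\phi)\,w\,dt
 \le\frac{16m\beta}{R^2}\int_0^\infty\phi^2w\,dt\\
 &\le\frac{16m\beta\,\phi(\sigma)^2}{R^2}\Big(\frac{4\beta}a+\frac{r_+}d\Big)
 \le\frac{C\gamma\sigma}R .
\end{align*}
With~\eqref{near}, this gives
\[
 \frac{\hat V_r'(\rho)}{P(B_\rho)}=\frac m\rho\,\tau(\rho)+\tau'(\rho)
 \ge\frac m\rho\Big(\tau(r_+)-\frac{C\log d}d\,\frac{\gamma\sigma}{k^2}\Big).
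\]
Part (a) follows because $\sigma\le4R/m$. In the situation of (b) we have
$\sigma\le r_+-r$, either because $\phi(\sigma)>1$ or because $\sigma\le R$. Hence
$\tau(r_+)=\int_0^{r_+-r}w\ge c\sigma$, and the right side is positive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{volume}]
Suppose first that $\gamma(0)<\gamma_0$. By~\eqref{sigma} and
$\phi_0\le e^{\beta R}$, this includes the case $\beta R\le6$.
Lemmas~\ref{crude} and~\ref{slope}(b) give
$|\Omega|\ge\hat V_0(r_P(G))\ge|B_R|\ge V_*$. So equality holds throughout, and
$r_P(G)=R=r_V(\Omega)$. By the equality case of the isoperimetric inequality,
$\Omega$ is a ball of radius~$R$.

Now let $\gamma(0)\ge\gamma_0$. We have $\rho_L\ge R$, since otherwise
\eqref{master} with $r=0$ and~\eqref{iso} would give $|\Omega|>P(L)R/d>|L|$. Let
$r_1$ be the first $r\ge0$ at which $\gamma(r)=\gamma_0$ or $r_+=\rho_L$.
Then~\eqref{master} is available for all $r\le r_1$. By Lemma~\ref{slope}(b),
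\[
 \hat V_{r_1}(\rho_L)\ge V_+(r_1)\ge V_*/2 .
\]
If $\rho_L>r_V(L)$, then $P(L)=e\,P(B_{\rho_L})$, and~\eqref{master} would give
$|\Omega|\ge eV_*/2>V_*$. Therefore
\[
 |L|=|B_{\rho_L}|,\qquad P(L)=\kappa\,P(B_{\rho_L})\quad\text{with }1\le\kappa\le e .
\]

The volume $|K|$ depends continuously on~$r$. Let $r$ be the first point of
$[0,r_1]$ at which
\begin{equation}\label{stop}
 |\Omega|+|K|\le|B_{r_+}| ,
\end{equation}
or $r=r_1$ if there is none. In the latter case $\gamma(r)=\gamma_0$,
because~\eqref{stop} holds when $r_+=\rho_L$. If $r>0$, then
\[
 |K|\ge|B_{r_+}|-|\Omega|\ge|B_{r_+}|-|A(r)|=|B_{r_-}| .
\]
So $\vartheta(|K|)\ge V_-(r)$, which is also true for $r=0$. Thus
\[
 |\Omega|\ge V_-(r)+\kappa\,\hat V_r(\rho_L)+\frac\gamma{2k^2}\,|N| .
\]
If~\eqref{stop} holds, then $|N|\ge|B_{\rho_L}|-|B_{r_+}|$, and we apply
Lemma~\ref{slope}(a). If it does not, we apply Lemma~\ref{slope}(b). In both
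cases
\[
 |\Omega|\ge V_-(r)+V_+(r)=|A(r)|\ge V_*,
\]
and the first inequality is strict unless $\kappa=1$ and $\rho_L=r_+$. Hence
$|\Omega|=|A(r)|=V_*$ and, after a translation, $L=B_{r_+}$.

It remains to identify~$\Omega$. Let $W_j$ be a maximising sequence for $I(K)$.
By~\eqref{QU}, the corresponding test functions satisfy $Q(U_j)\to0$. The first
eigenvalue is simple and isolated, so $U_j-c_ju\to0$ in $L^2(\Omega)$, where $u$ is
the first eigenfunction and $c_j\in\Real$. All the $U_j$ equal $u_r(|x|)$ on the
open set $\Omega\cap\{D<\sigma-T\}\subset A(r)$. This set is non-empty, since
otherwise a smaller concentric ball would contain $\Omega$ and contradict the
minimality of~$L$. By analyticity, $u$ is a multiple of $u_r(|x|)$ on
$\Omega\setminus\{0\}$.

The Robin condition now forces $|X(|x|)|\ge\beta$ almost everywhere on
$\partial\Omega$, so $\partial\Omega$ does not meet~$A(r)$. As $A(r)$ is connected
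and meets $\Omega$, we have $A(r)\subset\Omega$. The volumes agree, so
$\Omega=A(r)$.
\end{proof}

\subsection*{The critical parameter}
\begin{proof}[Proof of Corollary~\ref{crit}]
Let $-k^2$ be the eigenvalue of the ball of volume~$V$. This ball is a maximiser
if and only if
\[
 F(r,\beta):=|A(r)|-|B_R|\ge0\qquad\text{for all }r>0,
\]
and the other maximisers then correspond to the zeros of~$F$. By scaling, the
condition depends only on $\beta/k$, which increases from $0$ to $1$
with~$|\alpha|$. We normalise $k=1$. Call $(r,\beta)$ a \emph{tie} if $r>0$ and
$F(r,\beta)=0=\min F(\cdot,\beta)$. We claim that $\partial_\beta F<0$ at every tie.

Put $b:=\beta R$, $p:=1+b/d$, $t:=r_+/R$ and $x:=t^d-1=(r_-/R)^d$. The first
paragraph of the preceding proof, applied to $\Omega=A(r)$, shows that $b\ge6$.
Since $V_*=|B_R|$, the bounds \eqref{Vbound}, \eqref{T} and~\eqref{aR} give
$b\le Cd^2\log(1+4b/m)$, so $b\le d^3$. The constant test function on $A(r)$ gives
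$\beta P(B_{r_+})\le k^2|B_R|$, so $t^m\le p$ by~\eqref{aR}. It follows that
$x\le p^{d/m}-1\le2b/d$. By the convexity of $t\mapsto t^m$, also
$x\le d(t-1)(1+p)/2$.

Let $z:=aR-m\beta$. By~\eqref{aR}, $z\le m\beta/(m+b)$ and $aR/z\ge pd$. Using
$\partial_\beta r_\pm=\pm1/X'(r_\pm)$, we obtain
\begin{align*}
 \frac{z\,\partial_\beta F}{d\,|B_R|}
 &=\frac{1+x}{1+aR(t-1)/z}-1+\frac{xz}{ar_-+m\beta}\\
 &\le-\frac{x(p-1)}{1+p+2px}+\frac x{m+b}.
\end{align*}
This is negative, because
\[
 (p-1)(m+b)\ge pb\,(1-1/d)>2p(1+x)\ge1+p+2px .
\]
The claim is proved.

We have $F>0$ for large~$r$. By~\eqref{dr}, also $F>0$ for small $r>0$, since
$\Lambda_-\to\infty$ as $r\to0$. Both statements are locally uniform in~$\beta$.
Let $\beta_*$ be the infimum of those $\beta$ for which $F(r,\beta)\le0$ for some
$r>0$. It is positive, as only the ball is optimal when $\beta R\le6$. It is less
than $1$ by \cite[Thm.~1]{FK}, which says that any given shell beats the ball of
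the same volume for large~$|\alpha|$.

By compactness there is a tie at~$\beta_*$. By the claim, $\min F(\cdot,\beta)<0$ on
a maximal interval $(\beta_*,\beta_1)$. Suppose $\beta_1<1$. As
$\beta\uparrow\beta_1$, minimisers $r(\beta)$ accumulate at a tie, and near it the
claim gives $F(r(\beta),\beta)>F(r(\beta),\beta_1)\ge0$. This is a contradiction.
So $\beta_1=1$, and the corollary follows from Theorem~\ref{main}.
\end{proof}

\end{document}
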